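\documentclass[reqno,11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathbin{\triangle}}
\setlist[enumerate]{label=(\roman*),leftmargin=10mm}

\title{Optimal packings of Hamilton cycles in the central levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gray code, Hamilton decomposition, hypercube, middle levels, local lemma}

\begin{document}

\begin{abstract}
Gregor, Mi\v{c}ka, and M\"utze proved that the middle $2\ell$ levels of the $(2m+1)$-dimensional hypercube contain a Hamilton cycle.
We show that for all sufficiently large~$m$ and every $1\le \ell\le m+1$, they contain $\lfloor (m+\ell)/2\rfloor$ pairwise edge-disjoint Hamilton cycles.
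This is best possible, as the minimum degree is~$m+\ell$.
In particular, the middle levels graph has a Hamilton decomposition for all sufficiently large~$m$.
We also show that the number of Hamilton cycles is $(\Theta(m))^N$, where $N$ is the number of vertices, and that it is $((1+o(1))m/\ee)^N$ for the middle levels graph.
\end{abstract}

\maketitle

\section{Introduction}

The vertices of the \emph{hypercube}~$Q_n$ are the bitstrings of length~$n$, and two of them are adjacent if their Hamming distance is~1.
The \emph{level} of a vertex is its number of~1s.
For $n=2m+1$ and $1\le\ell\le m+1$, let $Q_{n,\ell}$ be the subgraph induced by the levels $m+1-\ell,\ldots,m+\ell$.
These graphs interpolate between the \emph{middle levels graph}~$Q_{n,1}$ and the entire cube, and their Hamilton cycles are Gray codes for bitstrings of restricted weight.

Havel~\cite{Hav83} and Buck and Wiedemann~\cite{BW84} conjectured that $Q_{n,1}$ is Hamiltonian.
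This was proved by M\"utze~\cite{Mut16}, and a shorter proof appeared in~\cite{GMN18}.
The same question for general~$\ell$ is the \emph{central levels problem}.
After the case $\ell=2$ had been settled in~\cite{GJM22}, Gregor, Mi\v{c}ka, and M\"utze~\cite{GMM23} constructed a Hamilton cycle in~$Q_{n,\ell}$ for all~$m$ and~$\ell$.

Much more is true for the entire cube.
A \emph{Hamilton decomposition} of a graph is a partition of its edges into Hamilton cycles and at most one perfect matching, and it is classical that $Q_n$ has one~\cite{ABS90}.
The proof relies on the product structure of the cube, which is lost when levels are removed.

\subsection{Our results}

The minimum degree of~$Q_{n,\ell}$ is $m+\ell$, attained on its two outer levels.
Hence there are at most $\lfloor (m+\ell)/2\rfloor$ edge-disjoint Hamilton cycles.
We show that this bound is attained.

\begin{theorem}
\label{thm:pack}
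There is a constant~$m_0$ such that for any $m\ge m_0$ and $1\le\ell\le m+1$, the graph~$Q_{2m+1,\ell}$ has $\lfloor (m+\ell)/2\rfloor$ pairwise edge-disjoint Hamilton cycles.
\end{theorem}

The middle levels graph is $(m+1)$-regular, so the case $\ell=1$ reads as follows.

\begin{corollary}
For any $m\ge m_0$, the middle levels graph~$Q_{2m+1,1}$ has a Hamilton decomposition.
\end{corollary}

To the best of our knowledge, even two edge-disjoint Hamilton cycles were not known to exist in the middle levels graph for all large~$m$.
Our proof also counts Hamilton cycles.

\begin{theorem}
\label{thm:count}
Let $N$ be the number of vertices of~$Q_{2m+1,\ell}$ and let $\Delta$ be its maximum degree.
As $m\to\infty$, uniformly in~$\ell$, the number of its Hamilton cycles lies between
\[\Big((1-o(1))\frac{m+\ell}{\ee}\Big)^N\quad\text{and}\quad\Big((1+o(1))\frac{\Delta}{\ee}\Big)^N.\]
In particular, the middle levels graph has $((1+o(1))m/\ee)^N$ Hamilton cycles.
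\end{theorem}

For comparison, the constructions in~\cite{Mut16,GMN18} give $\frac14 2^{2^{\lfloor(m+1)/4\rfloor}}=\exp(N^{1/8+o(1)})$ Hamilton cycles for $\ell=1$.

Both theorems follow from a result that needs no symmetry.
For a graph $H\subseteq Q_n$ and $U\subseteq V(H)$, let $\partial U=\partial_HU$ be the set of edges with exactly one end in~$U$.
We call $H$ a \emph{$C$-expander} if its minimum degree~$\delta(H)$ is at least~$n^{0.9}$ and $|\partial U|\ge n^{-C}|U|$ whenever $|U|\le|V(H)|/2$.
A \emph{switcher} is a copy of a certain 25-vertex subgraph of~$Q_9$ with a directed root edge, defined in Section~\ref{sec:switch}.
A directed edge of~$Q_n$ is the root of at most~$n^8$ switchers.

\begin{theorem}
\label{thm:gen}
Let $C>0$ be fixed and let $n$ be sufficiently large.
Let $G\subseteq Q_n$ be a $d$-regular $C$-expander with $d\ge n/2$, and suppose that $G$ has a subgraph~$G'$ such that
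\begin{enumerate}
\item every vertex is incident with at most $n/\log^8n$ edges of~$G$ that are not in~$G'$;
\item every edge of~$G'$, in either direction, is the root of at least $n^8/\log^Cn$ switchers in~$G'$.
\end{enumerate}
Then $G$ has a Hamilton decomposition, and it has $((1+o(1))d/\ee)^{|V(G)|}$ Hamilton cycles.
\end{theorem}

Unlike the result of~\cite{GMM23}, Theorem~\ref{thm:pack} says nothing about small~$m$.
Our proof is probabilistic and gives a very large~$m_0$.
We have not been able to remove this restriction.

\begin{conjecture}
Theorem~\ref{thm:pack} holds with $m_0=1$.
\end{conjecture}

\subsection{Related work}

The middle levels theorem has been strengthened in other directions.
The graph is Hamilton-laceable for $m\ge2$~\cite{GMeM23}, and it has a Hamilton cycle with $(2m+1)$-fold rotational symmetry~\cite{MMM22}; see also the survey~\cite{Mut23}.
Hamilton decompositions of the closely related odd graphs were conjectured by Meredith and Lloyd~\cite{ML73}.
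Vertex-transitivity alone does not guarantee such a decomposition~\cite{BD15}.
Theorem~\ref{thm:gen} also applies to~$Q_n$ itself, where it sharpens the lower bounds on the number of Hamilton cycles from~\cite{PP01,FS09}.

Brada\v{c} and Janzer~\cite{BJ26} proved that regular bipartite sublinear expanders on $N$ vertices are Hamiltonian if the degree exceeds a large power of~$\log N$.
Christoph, Hunter, and Sudakov~\cite{CHS26} showed that expansion survives vertex sampling, under a condition that requires degree~$\omega(\log N)$.
Our graphs have degree only~$\Theta(\log N)$, so these results do not apply.

\subsection{Proof ideas}

We partition the vertices randomly into $n^{o(1)}$ classes, and the edges into exactly regular \emph{blocks}, with most edges lying in blocks that join just two classes.
Every future Hamilton cycle, or \emph{color}, follows a cyclic route through the classes and receives a perfect matching of each block on its route.
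K\H{o}nig's theorem then decomposes the graph into cycle factors.
Winding around a reduced graph and then merging cycles by exchanges between factors is an approach known from dense graphs, in particular from the work of K\"uhn and Osthus~\cite{KO13}.

To merge cycles we use the flipping 6-cycles of~\cite{Mut16,GMN18,GMM23}.
In a decomposition, the three edges that a flip adds must be taken from another color.
A switcher places them on one path of that color, in an order for which the exchange does no harm.
We prescribe switchers on a short part of every route, so that they link all cycles of each factor.

The main difficulty is to verify Hall's condition and similar cut conditions, as there are too many cuts for a union bound.
We show that every cut has a short local description, which lets us control all cuts at once by the local lemma.
Describing a set through a random sample is the idea behind Sapozhenko's containers~\cite{Sap87}.
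Counting cuts in order to sample edges goes back to Karger~\cite{Kar99}, and random walks were used to count cutsets in~\cite{EST24}.

\subsection{Outline of this paper}

Section~\ref{sec:prel} introduces switchers and the probabilistic tools.
In Section~\ref{sec:cuts} we describe cuts, and in Section~\ref{sec:match} we use this to find perfect matchings.
The blocks are constructed in Section~\ref{sec:blocks}.
We prove Theorem~\ref{thm:gen} in Section~\ref{sec:gen}, and we deduce Theorems~\ref{thm:pack} and~\ref{thm:count} in Section~\ref{sec:central}.

\section{Preliminaries}
\label{sec:prel}

\subsection{Notation and standard tools}

Throughout, $n$ is large, logarithms are natural, and implicit constants depend only on~$C$.
For a function~$b$ on a set~$U$ we write $b(U):=\sum_{v\in U}b(v)$.
A \emph{cycle factor} is a 2-regular spanning subgraph.
A vertex is \emph{even} or \emph{odd} according to its level.
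We let $\partial^+U$ and $\partial^-U$ be the sets of edges of~$\partial U$ whose end in~$U$ is even or odd, respectively.
In an $r$-regular graph with even side~$A$ and odd side~$B$ we have
\begin{equation}
\label{eq:bal}
|\partial^+U|-|\partial^-U|=r\big(|U\cap A|-|U\cap B|\big).
\end{equation}

We use Hall's theorem, K\H{o}nig's theorem that regular bipartite graphs decompose into perfect matchings, and the integrality of network flows; see~\cite{Sch03}.
In particular, an integer function~$b$ with sum zero on the vertices of a digraph is the net outflow of a $\{0,1\}$-valued flow, provided that every vertex set~$U$ is left by at least $b(U)$ arcs.

We also use two concentration inequalities; see~\cite{McD98}.
Consider a sum of independent variables, each within~$a$ of its mean, with total variance~$\nu$.
By \emph{Bernstein's inequality}, it deviates from its mean by at least~$s$ with probability at most $2\exp(-s^2/(2\nu+2as/3))$.
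For a function of independent variables in which the $i$th variable has effect at most~$c_i$, \emph{McDiarmid's inequality} gives the bound $2\exp(-2s^2/\sum c_i^2)$.

\subsection{Flipping 6-cycles and switchers}
\label{sec:switch}

View the vertices of~$Q_9$ as subsets of the set $\{1,2,3,a_1,a_2,a_3,b_1,b_2,b_3\}$.
Let $v_1,\ldots,v_6$ be the unions of $\{b_1,b_2,b_3\}$ with $\{1\}$, $\{1,2\}$, $\{2\}$, $\{2,3\}$, $\{3\}$, $\{1,3\}$, respectively.
They form a 6-cycle.
For $k=1,2,3$, let $v_i^k$ arise from~$v_i$ by replacing~$b_k$ with~$a_k$.
Put $w_i^k:=v_i\cup\{a_k\}$ for odd~$i$ and $w_i^k:=v_i\setminus\{b_k\}$ for even~$i$.
The \emph{model switcher} is the union of three edge-disjoint paths:
\begin{align*}
\text{the \emph{root}}\quad&(v_1,v_2),\\
\text{the \emph{main path}}\quad&(w_3^1,v_3,v_4,w_4^1,v_4^1,v_5^1,v_6^1,w_6^1,v_6,v_5,w_5^1),\\
\text{the \emph{helper path}}\quad&(v_1,v_6,w_6^2,v_6^2,v_5^2,v_4^2,v_3^2,w_3^2,v_3,v_2,w_2^3,v_2^3,v_3^3,v_4^3,v_5^3,w_5^3,v_5,v_4).
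\end{align*}
It has 25 vertices and 28 edges, and it lies in levels~4 and~5.
The two end edges of the main path are its \emph{tips}, and the rest of the main path is the \emph{core}.

A \emph{switcher} in~$Q_n$ is a labeled copy of the model under an embedding of~$Q_9$ as a subcube.
It is specified by the image of one vertex and an injection of the nine coordinates into the $n$ coordinates.
Thus, if the images of two adjacent vertices are fixed, there are at most $n^8$ switchers, and only $O(n^7)$ of them contain any given further vertex.

\begin{lemma}
\label{lem:flip}
Let $F,F'$ be edge-disjoint cycle factors.
Suppose that the root and the core of a switcher lie on different cycles of~$F$, and that its helper path lies in~$F'$.
Replace $F$ and~$F'$ by their symmetric differences with the 6-cycle $(v_1,\ldots,v_6)$.
This joins the two cycles of~$F$ into one, and it does not change the vertex sets of the cycles of~$F'$.
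\end{lemma}

\begin{proof}
The new cycle of~$F$ runs from~$v_1$ around the first cycle to~$v_2$, steps to~$v_3$, and runs around the second cycle to~$v_5$.
It then steps to~$v_4$, follows the core to~$v_6$, and returns to~$v_1$.
The helper path becomes $(v_1,v_2,\ldots,v_5,v_6,\ldots,v_3,v_4)$, which has the same vertices and the same ends.
\end{proof}

\subsection{Sampling with conflicts}

We use the local lemma in the following form.

\begin{lemma}
\label{lem:lll}
Consider finitely many independent variables~$\xi$ with weights $\gamma_\xi\in(0,1]$, and finitely many events~$\mathcal E$, each determined by a nonempty set of variables of total weight~$\gamma(\mathcal E)$.
Suppose that for every~$\xi$, the sum of $\Pr[\mathcal E]\ee^{\gamma(\mathcal E)}$ over the events involving~$\xi$ is at most~$\gamma_\xi/2$.
Then with probability at least $\exp(-\sum_\xi\gamma_\xi)$ none of the events occurs.
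\end{lemma}

\begin{proof}
Apply the general local lemma~\cite[Lemma~5.1.1]{AS16} with $x_{\mathcal E}:=\Pr[\mathcal E]\ee^{\gamma(\mathcal E)}\le1/2$, using $1-x_{\mathcal E}\ge\ee^{-2x_{\mathcal E}}$.
\end{proof}

\begin{lemma}
\label{lem:sample}
Let $\theta\ge\log^2n$, and consider finitely many \emph{objects}~$o$ with weights $q(o)\in[\ee^{-\theta},1]$.
Suppose that some pairs of distinct objects \emph{conflict}, and that the objects conflicting with any given one have total weight at most~$10^{-3}$.
Suppose also that finitely many sets of objects are designated as \emph{tests}, each with an integer \emph{order} $k\ge1$, and that every object lies in at most $\ee^{\theta k}$ tests of order~$k$.
Then there is a conflict-free set~$\mathcal S$ of objects such that every test~$\mathcal W$ of order~$k$ satisfies
\[\tfrac12q(\mathcal W)-100\theta k\le|\mathcal S\cap\mathcal W|\le\tfrac32q(\mathcal W)+100\theta k.\]
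\end{lemma}

\begin{proof}
Select each object~$o$ independently with probability~$q(o)$, and put $\gamma_o:=q(o)/100$.
The bad events are that two conflicting objects are selected or that a test fails.
By Bernstein's inequality, a test fails with probability at most $2\exp(-q(\mathcal W)/10-20\theta k)$.
The sum in Lemma~\ref{lem:lll} is therefore at most $10^{-3}\ee^{1/50}q(o)+\sum_{k\ge1}2\ee^{-19\theta k}\le\gamma_o/2$.
\end{proof}

\section{Structure of cuts}
\label{sec:cuts}

\subsection{Codes and rules}

A \emph{code} of size~$k$ is a set of $k$ vertices of~$Q_n$, each labeled from an alphabet of constant size.
A \emph{rule} maps every code to a set of vertices, or every code to a set of edges, subject to two conditions.
The empty code yields the empty set, and membership of a vertex or edge depends only on the part of the code within some constant distance~$\rho$ of it.
Distances are measured in~$Q_n$.
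On one occasion we measure them in a supergraph of~$Q_n$ of maximum degree at most~$2n$, which makes no difference to what follows.

Join two vertices of a code if their distance is at most $2\rho+1$, and call the code \emph{connected} if the resulting graph is connected.
A graph of maximum degree~$\Delta$ has at most $(\ee\Delta)^k$ connected $k$-sets containing a given vertex.
Hence only $n^{O(k)}$ connected codes of size~$k$ come within distance~$O(1)$ of a given vertex.

Fix a family of $n^{O(1)}$ rules.
A set has \emph{complexity~$k$} if one of the rules produces it from a code of size at most~$k$.
Here $k$ may be any nonnegative real, and a set of complexity less than~1 is empty.
A set is \emph{basic of order~$k$} if one of the rules produces it from a connected code of size~$k$.
Every vertex or edge lies in $n^{O(k)}$ basic sets of order~$k$.

No vertex or edge sees two components of a code.
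Consequently, a set of complexity~$k$ is a disjoint union of basic sets whose orders add up to at most~$k$.
We will use this without further mention to extend additive inequalities from basic sets of order~$k$ to all sets of complexity~$k$.

\subsection{Describing a cut}

For a graph~$H$ and $U\subseteq V(H)$, let $f_U(v)$ be the fraction of neighbors of~$v$ that lie in~$U$, and let $g_U:=\min\{f_U,1-f_U\}$.
The parameter~$\lambda$ always ranges over the powers of~2 in $[1/(4n),1/2]$.

\begin{lemma}
\label{lem:cuts}
Fix~$C$.
To every graph $H\subseteq Q_n$ one can assign $O(\log n)$ rules, which inspect~$H$ only within distance~$O(1)$ of the code, such that the following holds.
Suppose that $H$ is a $C$-expander, let $U\subseteq V(H)$, and put $x:=|\partial U|/\delta(H)$.
\begin{enumerate}
\item If $|U|\le|V(H)|/2$, then there is a vertex set~$\widetilde U$ of complexity~$k$ with $|U\sd\widetilde U|=O(x)$, $k\le n^{-10}x$, and $k|\widetilde U|\le n^{-10}x^2$.
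\item The sets $\partial U$, $\partial^+U$, and $\partial^-U$ have complexity~$O(x)$.
\item There are vertex sets~$W_\lambda$ of complexity~$k_\lambda$ such that
\[g_U/4\le\sum_\lambda\lambda\one_{W_\lambda}\le2g_U\quad\text{and}\quad\sum_\lambda\lambda k_\lambda\le n^{-1/4}x.\]
\item There is an edge set~$E^*$ of complexity~$n^{-1/4}x$ with $|E^*|\le9|\partial U|$ that contains every edge of~$\partial U$ both of whose ends have less than a quarter of their edges in~$\partial U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rules will be apparent from the proof.
To define them for all~$H$, we let them ignore isolated vertices and vertices outside~$H$.
By passing to the complement we may assume that $0<|U|\le|V(H)|/2$, so $|U|\le n^{C+1}x$.

To prove~(i), let $p^t(v,u)$ be the $t$-step transition probability of the simple random walk on~$H$.
A walk of length~$t$ that ends at~$u$ stays within Hamming distance~$t$ of~$u$, and at least $t/2$ of its steps decrease this distance.
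At each of its vertices, at most $t$ edges do so.
Hence $p^t(v,u)\le2^t(t/n^{0.9})^{t/2}$.
Put $\pi:=n^{-2C-14}$ and fix a constant~$t$ for which this bound is at most~$\pi/n$.
As the degree measure is stationary, we have
\begin{equation}
\label{eq:walk}
\sum_v|\one_U(v)-p^t(v,U)|\le\sum_v\frac{\deg(v)}{\delta(H)}\Pr[\text{the $t$-step walk from $v$ uses }\partial U]\le2tx.
\end{equation}

Let $K$ contain each vertex of~$U$ independently with probability~$\pi$, and define
\[\widetilde U:=\{v\mid p^t(v,K)\ge\pi/2\}.\]
Say that $v$ \emph{fails} if $|p^t(v,K)-\pi p^t(v,U)|>\pi/6$.
By Bernstein's inequality this has probability~$\ee^{-\Omega(n)}$, and it is possible only within distance~$t$ of~$U$.
By Markov's inequality we can thus fix~$K$ so that $k:=|K|\le4\pi|U|$ and at most $x$ vertices fail.
Every other vertex of $U\sd\widetilde U$ contributes at least~$1/3$ to~\eqref{eq:walk}, so $|U\sd\widetilde U|=O(x)$.
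Since $k\le4n^{-C-13}x$ and $|\widetilde U|=O(n^{C+1}x)$, this proves~(i).
For~(ii), add the vertices of $U\sd\widetilde U$ to the code, with a label saying that their membership is to be reversed.

For the remaining parts, fix~$\lambda$ and put $S:=U\sd\widetilde U$.
Let $K'$ contain each vertex of~$S$ independently with probability $\pi':=\min\{1,n^{-0.4}/\lambda\}$.
The expected size of~$K'$ is $O(n^{-0.4}x/\lambda)$, and the function
\[\widetilde f:=f_{\widetilde U}+\big(f_{K'\setminus\widetilde U}-f_{K'\cap\widetilde U}\big)/\pi'\]
has expectation~$f_U$.
Call $v$ \emph{wrong} if $|\widetilde f(v)-f_U(v)|>\lambda/4$.
This requires that $\pi'<1$ and that $v$ has a neighbor in~$S$.
As $\sum_vf_S(v)\le n^{0.1}|S|$, only $O(n^{-0.3}x/\lambda)$ vertices satisfy $f_S(v)>\lambda n^{0.4}$.
For any other~$v$, the random terms of~$\widetilde f(v)$ have size at most $\lambda n^{-0.5}$ and total variance at most $\lambda^2n^{-0.1}$, so $v$ is wrong with probability $\exp(-\Omega(n^{0.1}))$.
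We can therefore fix~$K'$ so that $|K'|$ and the number of wrong vertices are both $O(n^{-0.3}x/\lambda)$.

Take the set of all~$v$ with $\min\{\widetilde f(v),1-\widetilde f(v)\}\ge3\lambda/2$, and correct it at the wrong vertices.
We obtain a set~$W_\lambda$ with
\[\{v\mid g_U(v)\ge2\lambda\}\subseteq W_\lambda\subseteq\{v\mid g_U(v)\ge\lambda\}.\]
Its code consists of~$K$, $K'$, and the corrections, so it has size $k_\lambda=O(n^{-0.3}x/\lambda)$.
As all nonzero values of~$g_U$ lie in $[1/n,1/2]$, summing over~$\lambda$ proves~(iii).

In the same way, the threshold $\widetilde f\ge1/2$ for $\lambda=1/2$ yields a set~$W^*$ of complexity $O(n^{-0.3}x)$ with $\{v\mid f_U(v)\ge3/4\}\subseteq W^*\subseteq\{v\mid f_U(v)>1/4\}$.
Every vertex of $U\sd W^*$ has at least a quarter of its edges in~$\partial U$, so the degrees of these vertices add up to at most~$8|\partial U|$.
Hence $E^*:=\partial W^*$ satisfies~(iv).
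\end{proof}

From now on, complexity and basic sets in a graph refer to the rules from Lemma~\ref{lem:cuts}.

\section{Perfect matchings with prescribed edges}
\label{sec:match}

In this section $R$ is an $r$-regular $C$-expander, and for $U\subseteq V(R)$ we write $x:=|\partial U|/r$.
An edge set~$F$ is \emph{thin} if $|F\cap\partial U|\le|\partial U|/100$ for all~$U$.
A matching~$P$ is \emph{sparse} if all vertex sets~$W$ and edge sets~$E$ of complexity~$k$ satisfy
\[|V(P)\cap W|\le\frac{3|W|}{\log n}+n^{0.1}k\quad\text{and}\quad|P\cap E|\le\frac{3|E|}{r\log n}+n^{0.1}k.\]
Both properties are inherited by subsets.

\begin{lemma}
\label{lem:hall}
Suppose that a sparse matching~$P$ cannot be extended to a perfect matching of~$R$ by edges from a set~$F$.
Then there is a set~$U$ with $\partial U\ne\emptyset$ such that at least $0.4|\partial U|$ edges of~$\partial^+U$ avoid~$V(P)$, and no edge of~$\partial^+U$ that avoids~$V(P)$ is in~$F$.
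\end{lemma}

\begin{proof}
Put $Z:=V(P)$.
By Hall's theorem there is a set~$S$ of even vertices outside~$Z$ whose set~$S'$ of $F$-neighbors outside~$Z$ is smaller than~$S$.
Among all sets~$U$ with $U\setminus Z=S\cup S'$, choose one that minimizes~$|\partial U|$.
It is neither empty nor equal to~$V(R)$, so $\partial U\neq\emptyset$, and no edge of~$F\cap\partial^+U$ avoids~$Z$.

By minimality, every $z\in Z$ has at most half of its edges in~$\partial U$, so it has exactly $rg_U(z)$ such edges.
Sparseness, Lemma~\ref{lem:cuts}~(iii), and the bound $g_U(V(R))\le2x$ give
\[g_U(Z)\le4\sum_\lambda\lambda|Z\cap W_\lambda|\le\frac{24}{\log n}\,g_U(V(R))+4n^{-0.15}x=o(x).\]
Hence only $o(|\partial U|)$ edges of~$\partial U$ meet~$Z$.
Moreover, by Lemma~\ref{lem:cuts}~(iv) and sparseness,
\[|P\cap\partial U|\le4g_U(Z)+|P\cap E^*|=o(x).\]
As $|S|>|S'|$, the odd vertices of~$U$ outnumber the even ones by at most $|P\cap\partial U|$.
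Now \eqref{eq:bal} yields $|\partial^+U|\ge(1/2-o(1))|\partial U|$, and the lemma follows.
\end{proof}

An edge set \emph{connects} a partition of~$V(R)$ if it forms a connected graph once every part is contracted to a vertex.

\begin{lemma}
\label{lem:match}
Let $s\le r/\log^5n$, and let $F_0$ be a union of at most three thin sets.
\begin{enumerate}
\item Any pairwise disjoint sparse matchings $P_1,\ldots,P_s\subseteq F_0$ extend to pairwise disjoint perfect matchings, such that the set of added edges is thin and disjoint from~$F_0$.
\item Let $\mathcal P_1,\ldots,\mathcal P_s$ be partitions of~$V(R)$ into parts of size at least~$\log^4n$.
There are pairwise disjoint sparse matchings $P_1,\ldots,P_s$, whose union is thin and disjoint from~$F_0$, such that $P_c$ connects~$\mathcal P_c$ for every~$c$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts we apply Lemma~\ref{lem:sample} with $\theta=\log^2n$.
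The objects are the pairs $(e,c)$ with $e\in E(R)\setminus F_0$ and $1\le c\le s$, and objects with the same edge conflict.
For every basic edge set~$E$ we test the set of objects whose edge is in~$E$.
A test always has the order of its basic set, so each object lies in $n^{O(k)}\le\ee^{\theta k}$ tests of order~$k$.
The weights below add up to at most $\log^{-2}n$ on each edge.
By Lemma~\ref{lem:cuts}~(ii), at most $\frac32|\partial U|/\log^2n+O(\theta x)$ selected edges then lie in~$\partial U$, so the selected edges form a thin set.

For~(i), give every object the weight $(\log^3n)/r$.
For each~$c$ and each basic edge set~$E$, also test the objects $(e,c)$ for which $e\in E$ avoids~$V(P_c)$.
Suppose that $P_c$ cannot be extended by the edges selected for~$c$, and take~$U$ from Lemma~\ref{lem:hall}.
At least $0.37rx$ edges of~$\partial^+U$ avoid~$V(P_c)$ and are not in~$F_0$.
By Lemma~\ref{lem:cuts}~(ii), at least $0.18x\log^3n-O(\theta x)>0$ of them are selected for~$c$, a contradiction.

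For~(ii), give every object the weight $1/(r\log n)$, and let $(e,c)$ and $(e',c)$ also conflict if $e$ and~$e'$ share a vertex.
The edges selected for~$c$ then form a matching~$P_c$.
We test the objects $(e,c)$ for which $e$ lies in a given basic edge set, and those for which $e$ meets a given basic vertex set.
These tests make~$P_c$ sparse.

To get connectivity, we first subdivide the parts of~$\mathcal P_c$ so that their sizes lie between $\log^4n$ and $3\log^4n$.
Let $U$ be a nonempty union of parts with $|U|\le|V(R)|/2$, and take~$\widetilde U$ from Lemma~\ref{lem:cuts}~(i).
The union of the parts that have more than half of their vertices in~$\widetilde U$ differs from~$U$ in only $O(x/\log^4n)$ parts.
Mark one vertex in each of these parts and add it to the code of~$\widetilde U$.
This describes~$\partial U$ by a code of size $O(x/\log^4n)$.
The description is a rule if distances are measured in~$Q_n$ with a clique added on every part.
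We include the tests for~$c$ that come from the basic edge sets of this rule.
Then
\[|P_c\cap\partial U|\ge0.48x/\log n-O(\theta x/\log^4n)>0,\]
so $P_c$ connects~$\mathcal P_c$.
\end{proof}

\section{Block construction}
\label{sec:blocks}

In this section and the next, $G$ and~$G'$ are as in Theorem~\ref{thm:gen}, and $A$ and~$B$ are the even and the odd side of~$G$.
We always use the rules of Lemma~\ref{lem:cuts} for the constant~$C+3$.
Put
\[L:=\big\lceil\exp(\sqrt{\log n})\big\rceil=n^{o(1)},\qquad\tau:=\frac1{2L+1},\qquad\mu:=(2\tau)^{23}n^8.\]
We will partition $A$ and~$B$ into \emph{classes} $A_0,\ldots,A_L$ and $B_0,\ldots,B_L$.
A \emph{pattern} is an injective map that sends the level-4 vertices of the model switcher to the symbols $A_1,\ldots,A_L$ and its level-5 vertices to $B_1,\ldots,B_L$.
A switcher \emph{follows} the pattern if each of its vertices lies in the assigned class.

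\begin{lemma}
\label{lem:blocks}
Let $r_{ij},r_{ij}^+,r_{ij}^-$, $1\le i,j\le L$, be integers with
\[\big|r_{ij}-d(L-1)/L^2\big|\le n^{0.6},\qquad\big|r^\pm_{ij}-d/(2L^2)\big|\le n^{0.6},\qquad\sum_{i,j}(r_{ij}^++r_{ij}^-)=d,\]
such that all row and column sums of the matrix $(r_{ij}+r^+_{ij}+r^-_{ij})$ equal~$d$.
Then there are classes with $|A_0|=|B_0|\le|A_i|=|B_j|$ for all $i,j\ge1$, and a partition of the edges of~$G$ into \emph{blocks} $R_{ij},J^+_{ij},J^-_{ij}$, $1\le i,j\le L$, with the following properties.
\begin{enumerate}
\item $R_{ij}$ is an $r_{ij}$-regular $(C+3)$-expander on $A_i\cup B_j$, in which every vertex has $O(r_{ij}/\log^8n)$ edges outside~$G'$.
\item $J^\pm_{ij}$ is $r^\pm_{ij}$-regular on $A_0\cup A_i\cup B_0\cup B_j$, and $J_{ij}^-$ has no edge between $A_0$ and~$B_0$.
\item For every pattern, each edge of~$G$ lies in at most $2\mu$ switchers that follow it.
Each edge of~$G'$ between the two classes of the root is the root of at least $\mu/(2\log^Cn)$ switchers that follow the pattern and have all other edges in $G'\cap\bigcup_{i,j}R_{ij}$.
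\end{enumerate}
\end{lemma}

\begin{proof}
We first choose the blocks at random and then repair their degrees in four steps.

\smallskip\noindent\emph{The random choice.}
Split each of $A$ and~$B$ into \emph{cells} of size $2L+1$ and at most $2L$ leftover vertices.
The leftover vertices go to the class with index~0.
Each cell is distributed uniformly at random, with one vertex going to the class with index~0 and two vertices to every other class of its side.
This gives the required class sizes.
We call the graphs $G[A_i\cup B_j]$, $i,j\ge0$, \emph{pairs}.
Every edge is assigned to a block independently, with the following probabilities for $i,j\ge1$:
\[\renewcommand{\arraystretch}{1.4}
\begin{array}{l|ccc}
\text{edge between}&R_{ij}&J_{ij}^+&J_{ij}^-\\\hline
A_i\text{ and }B_j&1-\frac{L+1}{2L^2}&\frac{2L+3}{8L^2}&\frac{2L+1}{8L^2}\\
A_i\text{ and }B_0,\text{ or }A_0\text{ and }B_j&0&\frac{2L-1}{4L^2}&\frac{2L+1}{4L^2}\\
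A_0\text{ and }B_0&0&\frac1{L^2}&0
\end{array}\]
Given that a vertex without leftover neighbors lies in one of the classes of a block, its expected degree in this block is exactly $d(L-1)/L^2$ for~$R_{ij}$ and $d/(2L^2)$ for~$J_{ij}^\pm$.

Put $\eps_s:=n^{(s-6)/20}$ for $0\le s\le4$.
Independently of all this, each edge is \emph{reserved} for at most one step $s\in\{1,2,3,4\}$, where step~$s$ has probability~$\eps_s$.
A reserved edge also picks one of the $3L^2$ blocks uniformly at random.
If it picks~$\beta$, we say that it is reserved for~$(s,\beta)$, and it may only be moved when $\beta$ is repaired in step~$s$.

The \emph{error}~$b_\beta(v)$ of a block~$\beta$ at a vertex $v\in A$ is its degree in~$\beta$ minus the required degree.
For $v\in B$ we reverse the sign.
The error vanishes outside the classes of~$\beta$, and its sum over all vertices is zero.

We claim that the following properties hold simultaneously with positive probability.
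Here $W$ is any basic vertex set and $E$ is any basic edge set, of order~$k$, in the indicated graph.
\begin{enumerate}[label=(\alph*)]
\item For each vertex, its degree into each class, its number of edges outside~$G'$ into each class, and its degree in each block are within~$n^{0.6}$ of their expectations given the class of the vertex.
\item In~$G$, we have $|W\cap B_j|\ge\frac\tau2|W\cap B|-n^{0.1}k$.
In $G[A\cup B_j]$, we have $|W\cap A_i|\ge\frac\tau2|W\cap A|-n^{0.1}k$.
Here $i,j\ge0$.
\item In~$G$, at most $2\eps_s|E|+n^{0.1}k$ edges of~$E$ are reserved for step~$s$.
\item In any pair, at least $\eps_sL^{-5}|E|-n^{0.1}k$ edges of~$E$ are reserved for~$(s,\beta)$ and assigned to~$\beta'$.
Here $\beta$ is any block, and $\beta'$ is any block that has positive probability for this pair.
\item In~$G$, we have $|b_\beta(W)-\mathbb Eb_\beta(W)|\le n^3\sqrt{k|W|}$.
\item Property~(iii) holds, even if the lower bound only counts switchers whose non-root edges are unreserved.
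\end{enumerate}

Give the events in~(a) and~(f) the order $k=1$.
We check that every event of order~$k$ fails with probability $\exp(-\Omega(n^{0.1}k))$.
For~(a) this is McDiarmid's inequality.
For (b)--(d) it is Bernstein's inequality, where we first condition on the partition of~$B$ in the second half of~(b), and on all classes in~(d).
For~(e), note that $b_\beta(W)$ depends on $O(n|W|)$ cells and edges, each with effect~$O(Ln)$.

For~(f), condition on the two cells that contain the ends of the given edge.
Only $O(Ln^7)$ switchers through this edge have two vertices in one cell, since once all coordinates are chosen except for one in which these two vertices differ, at most $2L$ choices remain.
The same bound holds for switchers with a further vertex that is leftover.
Every other switcher that has the edge in the correct position follows the pattern with probability~$(2\tau)^{23}$.
If it does and lies in~$G'$, then with probability $1-o(1)$ its edges are unreserved and assigned to blocks~$R_{ij}$.
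Each variable has effect $O(Ln^7)$ on the counts, and the effects add up to~$O(n^8)$.
So a deviation of $n^{7.6}=o(\mu/\log^Cn)$ has probability $\exp(-\Omega(n^{0.2}/L))$.

The rules inspect their graph only near the code.
Thus an event of order~$k$ involves $n^{O(1)}k$ variables, and each variable is involved in $n^{O(k)}$ such events.
Lemma~\ref{lem:lll} applies with all weights equal to $\exp(-\log^2n)$, and it shows that
\begin{equation}
\label{eq:prob}
\Pr[\text{(a)--(f) hold}]\ge\exp(-o(|V(G)|)).
\end{equation}
Fix such an outcome.
By~(a), all pairs and all graphs $G[A\cup B_j]$ have minimum degree at least~$n/L^2$.

\smallskip\noindent\emph{Cuts in pairs.}
We show that for every pair~$H$ and every $U'\subseteq V(H)$ there is a set $U\subseteq V(G)$ with
\begin{equation}
\label{eq:ext}
U\cap V(H)=U'\quad\text{and}\quad|\partial_GU|\le L^7|\partial_HU'|.
\end{equation}
We pass from~$G$ to $G[A\cup B_j]$ and then to $H=G[A_i\cup B_j]$.
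Each time, a graph~$H_2$ arises from a graph~$H_1$ by restricting one side~$Y$ to a class~$Y'$.
Suppose that $H_1$ is a $(C+1)$-expander.
Extend $U'\subseteq V(H_2)$ to~$U$ by adding the vertices of $Y\setminus Y'$ that have more than half of their neighbors in~$U'$.
With $g_U$ and~$x$ taken in~$H_1$, we have
\[|\partial_{H_1}U|\le|\partial_{H_2}U'|+n\,g_U(Y)\quad\text{and}\quad g_U(Y')\le|\partial_{H_2}U'|/\delta(H_1).\]
Lemma~\ref{lem:cuts}~(iii) and~(b) give
\[g_U(Y)\le4\sum_\lambda\lambda|W_\lambda\cap Y|\le\frac8\tau\big(2g_U(Y')+n^{-0.15}x\big).\]
Together these yield $|\partial_{H_1}U|\le O(L^3)(|\partial_{H_2}U'|+n^{-0.15}|\partial_{H_1}U|)$, and so $|\partial_{H_1}U|=O(L^3)|\partial_{H_2}U'|$.
The first application shows that $G[A\cup B_j]$ is a $(C+1)$-expander.
The second then proves~\eqref{eq:ext}, and it shows that every pair is a $(C+2)$-expander.

Let $Z$ and~$Z'$ be the sets of edges of a pair~$H$ that are reserved for~$(s,\beta)$ and assigned to two given blocks, possibly equal, that have positive probability for~$H$.
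By~(d) and Lemma~\ref{lem:cuts}~(ii), every $U'\subseteq V(H)$ satisfies
\begin{equation}
\label{eq:cap}
|Z\cap\partial^+_HU'|+|Z'\cap\partial^-_HU'|\ge\eps_sL^{-6}|\partial_HU'|.
\end{equation}

\smallskip\noindent\emph{The errors are small on all cuts.}
Let $U\subseteq V(G)$ with $|U|\le|V(G)|/2$, and take $x$, $\widetilde U$, and~$k$ from Lemma~\ref{lem:cuts}~(i).
By~(a), we have $|b_\beta(U)-b_\beta(\widetilde U)|=O(n^{0.6}x)$.
Apart from the $O(Ln)$ leftover vertices and their neighbors, $\mathbb Eb_\beta$ equals some~$\kappa$ on~$A$ and $-\kappa$ on~$B$, where $|\kappa|\le n^{0.6}$.
From~\eqref{eq:bal}, (e), and the Cauchy--Schwarz inequality we obtain
\[|b_\beta(\widetilde U)|\le n^{0.6}|\partial_G\widetilde U|/d+O(Ln^2)+n^3\sqrt{k|\widetilde U|}.\]
If $\widetilde U\ne\emptyset$, then $k\ge1$ and so $x\ge n^{10}$, and the right-hand side is $O(n^{0.6}x)$.
In all cases we get $|b_\beta(U)|\le\eps_0|\partial_GU|$.
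By taking complements, this holds for every~$U$.

Moving an edge between two blocks can change $b_\beta(U)$ only if the edge is in~$\partial_GU$.
By~(c) and Lemma~\ref{lem:cuts}~(ii), at most $3\eps_s|\partial_GU|$ such edges are reserved for step~$s$.
Hence at the start of step~$s$ we will have
\begin{equation}
\label{eq:err}
|b_\beta(U)|\le4\eps_{s-1}|\partial_GU|=4n^{-1/20}\eps_s|\partial_GU|\quad\text{for all }\beta\text{ and }U.
\end{equation}

\smallskip\noindent\emph{Repairing the degrees.}
Let $\beta,\beta'$ be distinct blocks that have positive probability for a pair~$H$.
Let $Z$ and~$Z'$ be the sets of edges of~$H$ that are reserved for~$(s,\beta)$ and assigned to $\beta$ and~$\beta'$, respectively.
By moving edges of~$Z$ to~$\beta'$ and edges of~$Z'$ to~$\beta$, we can perform either of two operations in step~$s$.

First, we can \emph{clear one class} of~$H$, that is, make $b_\beta$ vanish on it.
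Indeed, by~\eqref{eq:cap} and~\eqref{eq:err} for singletons, each vertex~$v$ of the class has more than $|b_\beta(v)|$ edges in both $Z$ and~$Z'$.

Second, if $b_\beta$ vanishes outside~$H$, we can \emph{finish}~$\beta$, that is, make $b_\beta$ vanish everywhere.
Orient $Z$ from~$A$ to~$B$ and $Z'$ from~$B$ to~$A$.
For $U'\subseteq V(H)$ and $U$ as in~\eqref{eq:ext}, we have $b_\beta(U')=b_\beta(U)\le\eps_sL^{-6}|\partial_HU'|$ by~\eqref{eq:err}.
By~\eqref{eq:cap}, there is a $\{0,1\}$-valued flow with net outflow~$b_\beta$, and we move the edges that carry flow.

The four steps are as follows.
\begin{enumerate}[label=\arabic*.]
\item For all $i,j$, clear $A_0$ and~$B_0$ for $\beta=J^-_{ij}$, using $\beta'=J_{ij}^+$ and the pairs on $A_0\cup B_j$ and $A_i\cup B_0$.
\item For all $i,j$, finish $J_{ij}^-$ and~$R_{ij}$, using $\beta'=J_{ij}^+$ and the pair on $A_i\cup B_j$.
\item For $j\ne1$, clear~$A_i$ for $\beta=J^+_{ij}$, using $\beta'=J^+_{i1}$ and the pair on $A_i\cup B_0$.
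For $i\ne1$, clear~$B_j$ for $\beta=J^+_{ij}$, using $\beta'=J^+_{1j}$ and the pair on $A_0\cup B_j$.
As $G$ is $d$-regular, the row and column sums now force all errors to vanish outside $A_0\cup B_0$.
\item For $(i,j)\ne(1,1)$, finish $J_{ij}^+$, using $\beta'=J_{11}^+$ and the pair on $A_0\cup B_0$.
As $\sum(r_{ij}^++r_{ij}^-)=d$, the error of~$J_{11}^+$ now vanishes as well.
\end{enumerate}
The operations use disjoint sets of edges, and within one step none of them changes an error that another one has to correct.
No edge between $A_0$ and~$B_0$ enters a block~$J^-_{ij}$, so (ii) holds.
The block~$R_{ij}$ keeps its edges that are reserved for step~1, so it is a $(C+3)$-expander by~\eqref{eq:cap}.
The rest of~(i) follows from~(a), and (iii) follows from~(f).
\end{proof}

\section{Proof of Theorem~\ref{thm:gen}}
\label{sec:gen}

Let $h$ be the least integer with $2^{h-1}\ge\log^4n$, and put
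\[T:=\big\lceil\exp((\log n)^{1/3})\big\rceil,\qquad D:=\log^7n,\qquad r:=d/L.\]
Note that $(\log n)^{O(h)}=T^{o(1)}$ and $T=L^{o(1)}$.

\subsection{Routes}

Let $\mathcal K$ be the complete bipartite graph on the symbols $A_1,\ldots,A_L$ and $B_1,\ldots,B_L$.
We call its vertices \emph{nodes} and its edges \emph{links}.
Take $\lfloor d/2\rfloor$ colors and divide them into \emph{teams} of between $T^2$ and~$2T^2$ colors.

Fix a team.
For each of its colors~$c$ we choose the following structures, using nodes that have not been used before in this team.
We first choose a path~$\Sigma_1$ with two links, and a path with five links.
The first two links of the latter form~$\Sigma_2$, its middle link is the \emph{plus link}, and its last two links form~$\Sigma_3$.
The six links of $\Sigma_1,\Sigma_2,\Sigma_3$ are the \emph{socket links} of~$c$.

For every socket link~$\alpha$ we then choose $T$ \emph{schemes}.
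A scheme consists of disjoint paths $\Pi_1,\ldots,\Pi_h$, each on 11 new nodes and with both ends on the $B$-side, and of $2h-1$ patterns.
One pattern maps the root to~$\alpha$ and the main path to~$\Pi_1$.
For $1\le i<h$ and each end link of~$\Pi_i$, one pattern maps the root to this link and the main path to~$\Pi_{i+1}$.
Each pattern maps the remaining 12 vertices to new nodes.
Altogether the team uses $O(T^3h)=o(L)$ nodes.

The color~$c$ has $6T(2h-1)<T^2-1$ patterns.
We assign to them distinct \emph{helper colors} among the other colors of the team.
The \emph{zones} of~$c$ are the paths~$\Pi_i$ of its own schemes, together with the images of the helper path under the patterns for which $c$ is the helper color.
As $c$ helps each other color at most once, its $O(T^2)$ zones are disjoint from each other and from its paths $\Sigma_1,\Sigma_2,\Sigma_3$.

Any two disjoint paths in~$\mathcal K$ can be concatenated using at most one further node, and any path extends to a Hamilton cycle.
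So there is a Hamilton cycle of~$\mathcal K$, the \emph{route} of~$c$, that contains in this order
\[\Sigma_1,\quad\text{all zones of }c,\quad\text{a \emph{free link}},\quad\Sigma_2,\quad\text{the plus link},\quad\Sigma_3,\quad\text{a \emph{minus link}},\]
where the last five items are consecutive and the whole stretch has length~$O(T^2)$.
The links of this stretch other than the plus and the minus link are \emph{controlled}.

For every team independently, we now permute the nodes on each side of~$\mathcal K$ uniformly at random.
If $d$ is odd, we also take one perfect matching of~$\mathcal K$ and declare one of its links a plus link.
Let $r_{ij}^+$ and~$r_{ij}^-$ count the uses of~$A_iB_j$ as a plus or minus link, and let $r_{ij}$ count its other uses.
The equations required in Lemma~\ref{lem:blocks} then hold.
A team contributes at most $2T^2$ to each count.
By McDiarmid's inequality, we can fix the permutations so that the inequalities in Lemma~\ref{lem:blocks} hold as well, and so that every link is controlled for at most $O(dT^2/L^2)+n^{0.6}\le r/\sqrt L$ colors.

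Apply Lemma~\ref{lem:blocks}.
For a link $\alpha=A_iB_j$ write $R_\alpha:=R_{ij}$ and $r_\alpha:=r_{ij}=(1+o(1))r$.

\subsection{Cycle factors}

We will give every use of a link~$A_iB_j$ a perfect matching of $J^+_{ij}$, $J^-_{ij}$, or~$R_{ij}$, according to its type, so that these matchings partition~$E(G)$.
Let $F_c$ be the union of the matchings along the route of~$c$.

\begin{lemma}
\label{lem:factor}
For any such choice, $F_c$ is a cycle factor of~$G$, and each of its cycles contains a path of length two along $\Sigma_2$ or~$\Sigma_3$.
\end{lemma}

\begin{proof}
The route is the union of two perfect matchings of~$\mathcal K$.
One contains the plus link and the other the minus link, so each gives a perfect matching of~$G$.
The second of these has no edge inside $A_0\cup B_0$, so every cycle of~$F_c$ meets a class with positive index.
Deleting the plus and the minus link splits the route into~$\Sigma_3$ and a path containing~$\Sigma_2$.
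A cycle that meets a class on one of these two paths runs along the entire path.
\end{proof}

For odd~$d$, the extra matching of~$\mathcal K$ likewise gives a perfect matching of~$G$.

\subsection{Trees of switchers}

Fix a color~$c$, a socket link~$\alpha$ of~$c$, one of its schemes, and an edge $e\in R_\alpha\cap G'$.
We grow a random binary \emph{tree} of switchers with $h$ generations.
The first switcher has the root~$e$, and each tip of a switcher of generation $i<h$ is the root of a switcher of generation~$i+1$.
The switchers are chosen one by one.
Each is uniform among the switchers from the lower bound in Lemma~\ref{lem:blocks}~(iii) that follow the appropriate pattern of the scheme and meet the earlier switchers only in the ends of their root.
The last condition excludes $O(n^7\log^4n)$ switchers, so at least $\mu/(4\log^Cn)$ choices remain.

We give the color~$c$ to~$e$ and to all main paths, and we give each helper path the helper color of its pattern.
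We call~$c$ the \emph{owner} and $e$ the \emph{socket} of the tree.
A tree has at most $\sigma:=28\cdot2^h=O(\log^4n)$ edges.
Switchers of the same generation are vertex-disjoint, so the edges of one color in one block form a matching.

We apply Lemma~\ref{lem:sample} with $\theta=\log^6n$ to the following objects, for all $c$ and~$\alpha$ together.
\begin{itemize}
\item Every possible tree is an object, with weight $D/(r_\alpha T)$ times its probability.
\item Every edge of~$R_\alpha$ outside~$G'$, colored~$c$, is a \emph{bare} object of weight~$D/r_\alpha$. It is its own socket.
\end{itemize}
All weights are at least $n^{-O(\log^4n)}\ge\ee^{-\theta}$.
Let $q(e',c')$ be the total weight of the objects in which an edge $e'\in R_{\alpha'}$ has the color~$c'$.
This is zero unless $\alpha'$ is a socket link of~$c'$ or lies in a zone of~$c'$.
We claim that
\begin{equation}
\label{eq:load}
q(e',c')=D/r_{\alpha'}\ \text{ on socket links},\qquad q(e',c')\le1/(r\sqrt T)\ \text{ on zones}.
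\end{equation}

The first statement is immediate.
For the second, note that only one scheme contributes.
Fix a position in generation~$i$ of the binary tree, and sum over all sockets~$e$ the probability that the switcher in this position contains a given edge.
At most $2\mu$ switchers with the correct pattern contain this edge.
Each of them is chosen with probability at most $4(\log^Cn)/\mu$ once its root has appeared.
By induction, the sum is at most $(8\log^Cn)^i$.
Hence $q(e',c')\le2^h(8\log^Cn)^hD/(r_\alpha T)$, which proves~\eqref{eq:load}.
It follows that the objects containing a given edge, in any color, have total weight at most $2D/\sqrt L$.

Two objects conflict in each of the following cases:
\begin{itemize}
\item they share an edge;
\item they contain adjacent edges of the same color on the same link of a zone of that color;
\item they are bare, have the same color, and form a path along $\Sigma_1$, $\Sigma_2$, or~$\Sigma_3$ of that color.
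\end{itemize}
By~\eqref{eq:load} and Lemma~\ref{lem:blocks}~(i), the objects conflicting with a given one have total weight
\[O\big(\sigma D/\sqrt L+\sigma/\sqrt T+D/\log^8n\big)=o(1).\]

For every block~$R_{\alpha'}$ and each of its basic sets, we test the objects that have an edge of~$R_{\alpha'}$ lying in this edge set or meeting this vertex set.
We do this once for the edges of each color, and once without regard to color.
Each object lies in $n^{O(k)}$ tests of order~$k$.
Lemma~\ref{lem:sample} yields a conflict-free set of objects with the following properties.
\begin{enumerate}[label=(T\arabic*),leftmargin=12mm]
\item In each block~$R_{\alpha'}$, the edges of the selected objects form a thin set.
Indeed, at most $\sigma(3D/\sqrt L+O(\theta/r))|\partial U|$ of them lie in~$\partial U$.
\item On each link of a zone of~$c$, the selected edges of color~$c$ form a sparse matching.
Indeed, for sets of complexity~$k$, they cover $O(\sigma|W|/\sqrt T+\sigma\theta k)$ vertices of~$W$ and include $O(\sigma|E|/(r\sqrt T)+\sigma\theta k)$ edges of~$E$.
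\item On each socket link of~$c$, the selected sockets of color~$c$ contain a perfect matching.
Otherwise take~$U$ from Lemma~\ref{lem:hall} with $P=\emptyset$.
Then $\partial^+U$ contains at least $0.2Dx-O(\theta x)>0$ such sockets, a contradiction.
\end{enumerate}

Fix the perfect matchings from~(T3), and keep only the objects whose sockets they use.
The third kind of conflict gives one more property.
\begin{enumerate}[label=(T4),leftmargin=12mm]
\item Every path of length two that the matchings of color~$c$ form along $\Sigma_1$, $\Sigma_2$, or~$\Sigma_3$ contains the socket of a tree owned by~$c$.
\end{enumerate}

\subsection{Joining the cycles}

We next treat all controlled links that are neither socket links nor free links.
In each block we apply Lemma~\ref{lem:match}~(i), with the set from~(T1) as~$F_0$.
The prescribed matchings consist of the edges of the trees that we kept, and they are empty on links outside the zones.

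Let $\Gamma_c$ be the graph on~$V(G)$ formed by the matchings of color~$c$ chosen so far and by the edges~$v_2v_3$ of all switchers in trees owned by~$c$.
The socket and the main paths of such a tree lie in one component of~$\Gamma_c$.
Let $X$ and~$Y$ be the classes of the free link of~$c$, where $Y$ is the first class of~$\Sigma_2$.
All matchings of the route from the start of~$\Sigma_1$ up to~$X$ have now been chosen.
The last generation of a tree has $2^{h-1}$ vertices in each class of~$\Pi_h$, and the matchings lead from those in one class to distinct vertices of~$X$.
So the component of every tree owned by~$c$ contains at least $\log^4n$ vertices of~$X$.

Conversely, every vertex of~$X$ is connected in~$\Gamma_c$ to a path along~$\Sigma_1$, and every vertex of~$Y$ starts a path along~$\Sigma_2$.
By~(T4), each of these vertices lies in the component of a tree.
Therefore the components of~$\Gamma_c$ partition $X\cup Y$ into parts of size at least~$\log^4n$.

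In each block we apply Lemma~\ref{lem:match}~(ii) to these partitions, for all colors whose free link belongs to the block.
We then extend the resulting matchings by Lemma~\ref{lem:match}~(i).
In both applications $F_0$ consists of the set from~(T1) and all edges chosen since then, so it is a union of at most three thin sets.
At this point only perfect matchings have been removed from the blocks.
What is left of each block is regular, and its degree is the number of its remaining uses.
K\H{o}nig's theorem provides all remaining matchings, so the cycle factors~$F_c$ are now defined.

Add the new edges of~$F_c$ to~$\Gamma_c$.
Then $X\cup Y$ lies in a single component, which contains the sockets of all trees owned by~$c$.
By Lemma~\ref{lem:factor} and~(T4), every cycle of~$F_c$ contains such a socket.
Hence $\Gamma_c$ is connected.
In other words, we get a connected graph on the cycles of~$F_c$ if, for each switcher owned by~$c$, we join the cycle containing its root to the cycle containing its core.

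For every color choose a spanning tree of this graph, and apply Lemma~\ref{lem:flip} to the corresponding switchers one after the other.
All roots, cores, and helper paths are pairwise edge-disjoint, so each flip leaves those of the other switchers intact.
Each flip joins two cycles of its owner and preserves the vertex sets of the cycles of all other colors.
In the end every~$F_c$ is a Hamilton cycle, and we have a Hamilton decomposition of~$G$.

\subsection{Counting}

Put $N:=|V(G)|$.
By Br\'egman's theorem~\cite{Bre73}, a balanced bipartite graph with $N$ vertices and maximum degree~$\Delta$ has at most $(\Delta!)^{N/(2\Delta)}$ perfect matchings.
A Hamilton cycle is the union of two of them, so there are at most
\begin{equation}
\label{eq:upper}
(\Delta!)^{N/\Delta}=\big((1+o(1))\Delta/\ee\big)^N
\end{equation}
Hamilton cycles as $\Delta\to\infty$.

For the lower bound, keep the routes fixed, and choose the cells and leftover vertices in the proof of Lemma~\ref{lem:blocks} uniformly at random.
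The partition into classes is then uniform among all partitions with the given class sizes.
As no class has more than $N/(2L)$ vertices, there are at least $L^N\ee^{-o(N)}$ such partitions.
By~\eqref{eq:prob}, at least $L^N\ee^{-o(N)}$ of them admit blocks as in Lemma~\ref{lem:blocks}.

For each of these, run the construction up to the use of K\H{o}nig's theorem.
Consider the part of the route of the first color that lies between the minus link and~$\Sigma_1$.
Its matchings have $N'=(1-O(T^2/L))N$ edges in total.
They can be chosen arbitrarily in regular graphs of degree $(1-o(1))d/L$, and no flip affects them.
A $\rho$-regular bipartite graph with $s$ vertices on each side has at least $(\rho/\ee)^s$ perfect matchings~\cite{Ego81,Fal81}.
As $(N-N')\log n=o(N)$, this gives at least $(d/(\ee L))^N\ee^{-o(N)}$ choices.

Given the resulting Hamilton cycle, we can recover the partition and these matchings from the set of the other $N-N'$ edges and the classes of their ends.
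So each Hamilton cycle arises at most $\binom N{N-N'}(L+1)^{2(N-N')}=\ee^{o(N)}$ times.
Thus $G$ has at least $(d/\ee)^N\ee^{-o(N)}$ Hamilton cycles.
This completes the proof of Theorem~\ref{thm:gen}.
\qed

\section{Proof of Theorems~\ref{thm:pack} and~\ref{thm:count}}
\label{sec:central}

Put $n:=2m+1$ and $d:=m+\ell$.
Both theorems follow from Theorem~\ref{thm:gen}, the bound~\eqref{eq:upper}, and the next lemma.

\begin{lemma}
For all sufficiently large~$m$ and all $1\le\ell\le m+1$, the graph~$Q_{n,\ell}$ has a $d$-regular spanning subgraph~$G$ that satisfies the assumptions of Theorem~\ref{thm:gen} with $C=271$.
\end{lemma}

\begin{proof}
We start from edge weights of total~$d$ at every vertex, raise the weights of a sparse random edge set to~1, and round.
All implicit constants are absolute.

\smallskip\noindent\emph{Weights.}
For $n-d\le j\le d-1$, \emph{layer~$j$} is the set of the $n\binom{n-1}j$ edges between levels $j$ and~$j+1$.
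Give each edge~$e$ of this layer the weight
\[p(e)=p_j:=\frac dn+(-1)^{d-1-j}\,\frac{n-d}n\,a_j,\qquad\text{where}\quad a_j:=\binom{n-1}{d-1}\Big/\binom{n-1}j\le1.\]
Then $1/n\le p_j\le1$, and $p_j=1$ on the outer layers $j=n-d$ and $j=d-1$.
As $(n-j)a_j=ja_{j-1}$, the weights at every vertex add up to~$d$.
Call a layer and its edges \emph{heavy} if $p_j\ge\log^{-9}n$.
The layers with $d-1-j$ even have $p_j\ge1/2$, so every level is incident with a heavy layer.

For each heavy edge~$e$ in a layer~$j$, with either direction, we specify $\Omega(n^8)$ \emph{admissible} switchers with root~$e$.
If $d<3n/4$, we take those that lie within layer~$j$.
There are enough of them, since the model and its bitwise complement lie in one layer of~$Q_9$, and the ends of~$e$ have $\Omega(n)$ common 0s and $\Omega(n)$ common 1s.
If $d\ge3n/4$, we take those whose other eight coordinates are common 1s of the ends of~$e$ if $j\ge m$, and common 0s if $j<m$.
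In this case all layers are heavy, and all non-outer layers satisfy $a_j\le(n-d+1)/(d-1)\le1/2$.
Moreover, an admissible switcher meets an outer layer only if its root lies there.
In both cases, every edge~$e'$ of an admissible switcher with root~$e$ is heavy and satisfies
\begin{equation}
\label{eq:slack}
1-p(e)\le3(1-p(e')).
\end{equation}

\smallskip\noindent\emph{Planting switchers.}
Let $G_0$ contain each heavy edge independently with probability $\eps:=\log^{-10}n$.
We can choose~$G_0$ so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item Every directed heavy edge is the root of $\Omega(\eps^{27}n^8)$ admissible switchers with all other edges in~$G_0$.
\item It is also the root of $\Omega(n^8)$ admissible switchers with no other edge in~$G_0$.
\item Every edge is a non-root edge of $O(\eps n^8)$ admissible switchers whose root is in~$G_0$.
\end{enumerate}
Indeed, these bounds hold in expectation.
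Each edge has effect~$O(n^7)$ on each count, and the effects add up to~$O(n^8)$, so a deviation of~$n^{7.6}$ has probability $\exp(-\Omega(n^{0.2}))$.
Each count depends only on edges within constant distance, so Lemma~\ref{lem:lll} applies.

For every $e\in G_0$, fix a direction and divide the amount $1-p(e)$ equally among the switchers from~(b).
Each switcher adds its share to the weights of $v_1v_2,v_3v_4,v_5v_6$ and subtracts it from those of $v_2v_3,v_4v_5,v_6v_1$.
This preserves the total at every vertex and gives all edges of~$G_0$ the weight~1.
By~(b), (c), and~\eqref{eq:slack}, the weight of any other heavy edge~$e'$ changes by $O(\eps)(1-p(e'))$, so it stays in~$[0,1]$.
The remaining weights do not change.

By the integrality of network flows, we can round all weights up or down so that every vertex keeps the total~$d$, and its total within each layer is rounded up or down.
Let $G\supseteq G_0$ be the resulting $d$-regular graph, and let $G'$ consist of its heavy edges.
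Every vertex has at most $n/\log^9n+1$ edges outside~$G'$.
Together with~(a), this gives conditions (i) and~(ii) of Theorem~\ref{thm:gen}.

\smallskip\noindent\emph{Expansion.}
Let $U\subseteq V(G)$ and $s:=|\partial_GU|$.
By~(a), the ends of every heavy edge are joined by a path of length~5 in~$G$.
Hence $O(n^4s)$ heavy edges of~$Q_{n,\ell}$ leave~$U$.

Consider a level~$S$ and a heavy layer incident with it.
Join two independent uniform vertices of~$S$ by a uniformly random shortest path in this layer.
The path has length at most~$n$.
As coordinate permutations act transitively on the layer, the path uses each edge with probability at most~$n/|S|$.
Its ends are separated by~$U$ with probability at least $\min\{|S\cap U|,|S\setminus U|\}/|S|$.
So this minimum is $O(n^5s)$.
Consequently, $U$ differs in $O(n^6s)$ vertices from a union~$U^*$ of levels, and $|\partial_GU^*|=O(n^7s)$.

The degrees determine the number of edges of~$G$ in each layer, by counting upwards from the lowest level.
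For layer~$j$, this number is therefore
\[p_j\,n\binom{n-1}j\ge\binom{n-1}j\ge\frac1n\max\bigg\{\binom nj,\binom n{j+1}\bigg\}.\]
Thus, if $U^*$ separates two consecutive levels, both have $O(n^8s)$ vertices.
The level sizes decrease away from the middle, so the same bound holds for every level that $U^*$ separates from level~$m$.
It follows that $U^*$ or its complement has $O(n^9s)$ vertices, and the same is true for~$U$.
Hence $G$ is a 10-expander, and in particular a 271-expander.
\end{proof}

\end{document}
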